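\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{{\overline{\partial}}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\Def}{\mathrm{Def}}
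\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{Splitting of Deligne Cohomology for Hyperk\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Beauville's splitting conjecture and the Beauville--Voisin conjecture hold in Deligne cohomology. This is done for every irreducible hyperk\"ahler manifold with $b_2\ge 4$, for all of its powers, and for the total spaces of its small deformations. As applications, every cohomological relation among divisors, Chern classes and diagonals has torsion Abel--Jacobi invariant and no infinitesimal invariants, and the diagonal has a multiplicative K\"unneth decomposition in Deligne cohomology.
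\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This paper applies obstruction theory in bidifferential algebras to algebraic cycles on hyperk\"ahler manifolds. Beauville \cite{Bea07} predicted that the Bloch--Beilinson filtration on the rational Chow ring of a projective hyperk\"ahler manifold $X$ comes from a grading of that ring. With the refinements of Voisin \cite{Voi08} and Shen--Vial \cite{SV16}, the part of grade zero of each power $X^m$ should contain the divisors, the Chern classes and the diagonals, and should inject into cohomology. So a polynomial in these cycles which is homologically trivial should vanish. The first test for such a cycle is its Abel--Jacobi invariant. The next tests are the infinitesimal invariants which appear when $X$ moves in a family. Powers of a general curve of large genus fail both kinds of test \cite{Har83,GG03}.

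We show that hyperk\"ahler manifolds pass them. All these invariants live in the Deligne cohomology ring of the total space of a small deformation of $X^m$. Our main result (Theorem \ref{main}) is that this ring has the predicted grading whenever $b_2(X)\ge4$, a condition satisfied by every known example. The vanishing of the cycle class in $H^k(X^m,\Omega^k_{X^m/\QQ})$ needs no condition on $b_2$ (Corollary \ref{cycles}). We do not prove the conjectures in the Chow ring itself.

Earlier results do hold in the Chow ring, but they depend on the geometry of particular families. Among them are K3 surfaces \cite{BV04}, Fano varieties of lines and Hilbert schemes of small length \cite{Voi08}, and generalized Kummer varieties \cite{Fu15,FTV19}. For divisors alone one also has all Hilbert schemes of K3 surfaces \cite{MN22}, varieties of known type with a Lagrangian fibration \cite{Rie16}, and recently all varieties of $\mathrm{Kum}^3$-type \cite{FF26}. Our argument uses no model of $X$ and does not need $X$ to be projective. The closest result of this generality that we know is Contr\`o's theorem \cite{Con26} that compact hyperk\"ahler manifolds are strongly formal. Strong formality concerns the forms of one complex structure. Abel--Jacobi invariants depend in addition on the rational structure \cite{CCM81}, and infinitesimal invariants on the neighbouring complex structures. These are the two things we have to control.

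The plan of the proof has parallels with Hu's obstruction theory with twisted coefficients \cite{Hu25}, although no theorem of that paper is quoted. There are four ingredients:
\begin{enumerate}[(i)]
\item a third differential $D$, due to Verbitsky \cite{Ver96}, which gives a subalgebra $\ker D$ with a contractible ideal $\im D$ as in \cite{DGMS75};
\item a twisting coefficient which describes the whole Kuranishi family and commutes with $D$, so that the ideal stays contractible and structure equations can be solved inside it, uniquely up to homotopy (compare \cite[\S2.4--2.5]{Hu25});
\item a single obstruction to descending the resulting grading to $\QQ$, which takes the place of the Galois cohomology class in the descent of formality in \cite[\S3.2]{Hu25};
\item a weight argument: the obstruction is invariant under monodromy and has weight $-1$, while all monodromy invariants have even weight.
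\end{enumerate}

\section{Twisted bicomplex of a hyperk\"ahler manifold}

Throughout, $X$ is an irreducible hyperk\"ahler manifold, that is, a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. We refer to \cite{Bea83,Huy99} for the basic theory. We fix $m\ge1$ and put $M=X^m$. The algebra of smooth complex forms is denoted by $\cA$, and brackets of operators are graded commutators.

\subsection{Preliminaries}

By Yau's theorem each K\"ahler class on $X$ contains a metric $g$ with parallel complex structures $I,J,K=IJ=-JI$, where $I$ is the given one. Fix such a metric and give $M$ the product structure. What follows applies to both $X$ and $M$.

Let $E$ be a tensor product of copies of $T=T^{1,0}$ and $T^*$. The Levi-Civita connection acts on $\cA(E)$ as $\nabla=\del+\delbar$. Let $e_a$ be a local frame of $T$ with $g(e_a,\bar e_b)=\delta_{ab}$, and let $e^a$ be the dual frame.

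\begin{definition}[third differential]
We define $D=\sum_a\bar e^a\wedge\nabla_{J\bar e_a}$ on $\cA(E)$. It has bidegree $(0,1)$ and satisfies the Leibniz rule for wedge products and for contractions of $T$ with $T^*$.
\end{definition}

\begin{lemma}[cf.\ \cite{Ver96}]\label{identities}
\begin{enumerate}[(i)]
\item $D^2=[D,\del]=[D,\delbar]=[D,\delbar^*]=0$.
\item $[D,D^*]=[\delbar,\delbar^*]$.
\item On scalar forms, $D$ is a linear combination of the operators $d^c$ of $J$ and $K$, and $[D,d^*]=0$.
\end{enumerate}
\end{lemma}

A proof is recorded in Appendix \ref{appendix}. Let $\Pi$ and $G$ be the harmonic projection and the Green operator of the Laplacian in (ii). For forms and for currents we get
\begin{equation}\label{hodge}
\ker D=\im\Pi\oplus\im D,\qquad \eta=\Pi\eta+DD^*G\eta\quad\text{if }D\eta=0.
\end{equation}
On scalar forms and currents, $h=\frac12d^*G$ is a real operator. By (iii) it satisfies
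\begin{equation}\label{realhomotopy}
[d,h]=1-\Pi,\qquad h(\ker D)\subset\im D.
\end{equation}

\subsection{Twisting coefficient}

Deformations of $X$ are unobstructed, so the Kuranishi space $\Def$ is a small ball in $H^1(X,T)$. We recall the construction of the Kuranishi family \cite[\S5.3]{Kod86}. Let $\kappa_1(t)$ be the harmonic representative of $t$, and let $\kappa(t)\in\cA^{0,1}(T)$ be the power series which solves
\begin{equation}\label{kuranishi}
\kappa=\kappa_1+\tfrac12\delbar^*G[\kappa,\kappa].
\end{equation}
Then $\kappa$ is smooth on $X\times\Def$ and holomorphic in $t$. The family is the manifold $X\times\Def$ with the complex structure whose $(1,0)$-forms are spanned by the $dt_i$ and the forms $\alpha+\iota_\kappa\alpha$ with $\alpha\in T^*$. Here $\iota_\kappa$ is the degree zero derivation which sends $\alpha\in T^*$ to $\alpha\circ\kappa$ and kills functions and $(0,1)$-forms. Every deformation of $X$ is locally a pull-back of this family, and the fibres $X_t$ are irreducible hyperk\"ahler manifolds.

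\begin{proposition}\label{kappa}
For all $t$, the form $\kappa(t)$ is $D$-closed and $\del\kappa(t)\in\cA^{1,1}(T)$ is $D$-exact.
\end{proposition}

\begin{proof}
Since $\nabla$ has no torsion, $[\kappa,\kappa']=\iota_\kappa\del\kappa'+\iota_{\kappa'}\del\kappa$. So the bracket of two $D$-closed forms is $D$-closed, by Lemma \ref{identities}. Harmonic forms are $D$-closed and $\delbar^*G$ anticommutes with $D$. By induction, every Taylor coefficient in \eqref{kuranishi} is $D$-closed.

It follows that $D\del\kappa=0$. By \eqref{hodge} it remains to see that $\del\kappa$ is orthogonal to every harmonic $u\in\cA^{1,1}(T)$. The K\"ahler identity $\del^*=\sqrt{-1}[\Lambda,\delbar]$ shows that $\del^*u$ is $\delbar$-exact, and \eqref{kuranishi} gives $\delbar^*\kappa=0$. Hence $\langle\del\kappa,u\rangle=\langle\kappa,\del^*u\rangle=0$.
\end{proof}

\begin{definition}[small family]
Let $B$ be a point or a polydisc, with a holomorphic map to $\Def$. The associated \textbf{small family} $Y\to B$ is the $m$-th fibre power of the pull-back of the Kuranishi family. As a smooth manifold $Y=M\times B$, and its fibres are the $M_t=X_t^m$. Its \textbf{twisting coefficient} $\Theta$ is the derivation of $\cA(Y)$ which acts as $\iota_\kappa$ on each factor $X$ and kills the forms coming from $B$.
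\end{definition}

Let $\cA^{p;u,v}\subset\cA(Y)$ consist of the forms of holomorphic degree $p$ along $M$, for the undeformed complex structure, and of type $(u,v)$ along $B$. The nilpotent derivation $\Theta$ lowers $p$ by one, and $e^\Theta$ is an algebra automorphism. The Hodge filtration of $Y$ and the filtration by degree along $B$ are
\[
F^k=\bigoplus_{p+u\ge k}e^\Theta\cA^{p;u,v},\qquad L^r=\bigoplus_{u+v\ge r}e^\Theta\cA^{p;u,v}.
\]
Both are preserved by $d$. We write $F^kL^r$ for their intersection.

Let $D$ act on $\cA(Y)$ along $M$. It anticommutes with $d$. Since $[D,\iota_\kappa]=\iota_{D\kappa}$, Proposition \ref{kappa} gives the relation on which everything else rests:
\begin{equation}\label{commute}
[D,\Theta]=0.
\end{equation}
In particular $D$ preserves each summand $e^\Theta\cA^{p;u,v}$.

\subsection{Contractible ideal}

Put $\cZ=\ker D$ and $\cI=\im D$ in $\cA(Y)$. Then $\cZ$ is a differential subalgebra and $\cI$ is a differential ideal of $\cZ$.

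\begin{proposition}[contractibility]\label{contractible}
If $\Def$ is small enough, then for every small family and all $k,r\ge0$ the complex $(F^kL^r\cI,d)$ is acyclic. The same holds if we allow currents along $M$ which depend smoothly on the point of $B$.
\end{proposition}

\begin{proof}
The filtrations are finite, so we may pass to the graded pieces, first for $L$ and then for $F$. By \eqref{commute}, $e^\Theta$ identifies these pieces with sums of the spaces $\cI\cap\cA^{p;u,v}$. The differential acts fibrewise. Over $t$ it is the part of $e^{-\Theta}d_Me^{\Theta}$ which preserves $p$, namely
\[
\delbar_t=\delbar+[\del,\Theta_t].
\]
This operator has square zero and anticommutes with $D$. It is enough to contract the complex $(D\cA(M),\delbar_t)$ by an operator which depends smoothly on $t$.

Consider $P_t=[\delbar_t,\delbar^*]+\Pi$. At $t=0$ it is an isomorphism from the Sobolev space $W^{2,2}$ to $L^2$. For small $t$ it is still an isomorphism, and $[\delbar_t,\delbar^*]$ is still elliptic. By elliptic regularity $P_t$ is invertible on smooth forms and on currents, with inverse depending smoothly on $t$.

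Lemma \ref{identities} and $D\Pi=\Pi D=0$ show that $P_t$ commutes with $D$. So $P_t^{-1}$ preserves $\im D$. On $\im D$ we have $P_t=[\delbar_t,\delbar^*]$, which commutes with $\delbar_t$. Therefore $\delbar^*P_t^{-1}$ is a contraction.
\end{proof}

From now on $\Def$ is this small. Give $\cQ=\cZ/\cI$ the quotient filtrations.

\begin{corollary}\label{formal}
\begin{enumerate}[(i)]
\item The algebra maps $\cA(Y)\leftarrow\cZ\to\cQ$ are quasi-isomorphisms on every $F^kL^r$.
\item $\cQ=H^*(M,\CC)\otimes\cA(B)$, with the cup product and the differential of $B$. As a filtered complex it is the direct sum of the $H^i(M,\CC)\otimes\cA(B)$.
\item A constant $x\in H^*(M,\CC)$ lies in $F^k\cQ$ iff $x\in F^kH^*(M_t,\CC)$ for all $t\in B$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{commute}, the sequences $0\to\cZ\to\cA(Y)\xrightarrow{D}\cI\to0$ and $0\to\cI\to\cZ\to\cQ\to0$ are exact on every $F^kL^r$. This gives (i). For (ii), apply \eqref{hodge} fibrewise and note that $\Theta$ preserves the total degree along $M$.

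For (iii), $x\in F^k\cQ$ means that $e^{-\Theta_t}x\in F^kH^*(M,\CC)$ for all $t$, where $\Theta_t$ acts on $\ker D/\im D$. By (i) for $B=\{t\}$, the subspace $e^{\Theta_t}F^kH^*(M,\CC)$ is $F^kH^*(M_t,\CC)$.
\end{proof}

\section{Obstruction theory for differential characters}

\subsection{Differential character}

For a complex manifold $Y$ let
\[
\cD^k(Y)=H^{2k}\big(Y,\ \QQ\to\mathcal O\to\Omega^1\to\dots\to\Omega^{k-1}\big)
\]
be its analytic Deligne cohomology. We suppress the powers of $2\pi\sqrt{-1}$. Let $\Hh^*(Y)$ be the graded commutative $\QQ$-algebra of differential characters with values in $\CC/\QQ$, graded by the degree of the curvature. Those with values in $\RR/\QQ$ are called real. We use the following standard facts \cite{CS85,EV88,GS89,Bry99,HLZ03,HL08}.

\begin{enumerate}[(C1)]
\item There are ring maps $\curv$ from $\Hh^*(Y)$ to the closed forms and $\cl$ from $\Hh^*(Y)$ onto $H^*(Y,\QQ)$, which agree in de Rham cohomology. The kernel of $\cl$ is the image of a map $a:\cA^{*-1}(Y)\to\Hh^*(Y)$, and $\ker a$ consists of the closed forms with rational class. Moreover
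\[
\curv a(\eta)=d\eta,\qquad a(\eta)\cdot x=a(\eta\wedge\curv x).
\]
\item $\cD^k(Y)=\{x\in\Hh^{2k}(Y):\curv x\in F^k\}/a(F^k)$, compatibly with products, with pull-backs and with integration over a compact factor. The natural map $\cD^k(Y)\to H^k(Y,\Omega^k)$ is given by the $(k,k)$-part of the curvature.
\item A connection $\nabla$ on a complex vector bundle has characters $\widehat\ch_k(\nabla)$ whose curvatures are its Chern character forms. They are real if $\nabla$ is unitary. If $C_u$ is the curvature of $\nabla+u\gamma$, then
\[
\widehat\ch_k(\nabla+\gamma)-\widehat\ch_k(\nabla)=a\Big(\mathrm{const}\int_0^1\tr(\gamma\wedge C_u^{k-1})\,du\Big).
\]
If the bundle is holomorphic and $\nabla^{0,1}$ is its $\delbar$-operator, then $\widehat\ch_k(\nabla)$ represents its Chern character in $\cD^k(Y)$.
\item A closed complex submanifold $W$ of codimension $k$, together with a current $\gamma$ such that $\delta_W+d\gamma$ is smooth, defines a character $[W,\gamma]$ with that curvature. It is real if $\gamma$ is real. One has $[W,\gamma+\eta+du]=[W,\gamma]+a(\eta)$ for a smooth form $\eta$ and a current $u$. If $\gamma\in F^k$, then $[W,\gamma]$ represents the cycle class of $W$ in $\cD^k(Y)$.
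\end{enumerate}

\subsection{Square-zero extension}

Characters with harmonic curvature, as used in \cite{Har83,GS89}, are in general not closed under products. The next definition gives a substitute.

\begin{definition}[reduction]
A \textbf{reduction} of a compact K\"ahler manifold $N$ is a differential graded subalgebra $\cZ\subset\cA(N)$ with a graded ideal $\cI\supset d\cZ$ such that, for all $k\ge0$, the inclusion $F^k\cZ\to F^k\cA(N)$ is a quasi-isomorphism and $F^k\cI$ is acyclic. Its \textbf{character ring} is
\[
R=\{x\in\Hh^*(N):\curv x\in\cZ\}/a(\cI).
\]
\end{definition}

By (C1), $a(\cI)$ is an ideal, so $R$ is a ring. Note that an exact form in $\cZ$ lies in $d\cZ\subset\cI$. Hence
\begin{equation}\label{exact}
F^k\cZ\cap\im d=d(F^k\cI).
\end{equation}

\begin{example}\label{standard}
By Proposition \ref{contractible} and Corollary \ref{formal}, the single pair $(\ker D,\im D)$ in $\cA(M)$ is a reduction of $M_t$ for every $t\in\Def$. We denote its character ring by $R(M)$. This ring does not depend on $t$.
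\end{example}

\begin{lemma}\label{extension}
The character ring is a square-zero extension
\[
0\to H^{*-1}(N,\QQ)\otimes\CC/\QQ\xrightarrow{\ a\ }R\xrightarrow{\ \cl\ }H^*(N,\QQ)\to0,
\]
and the right module structure on the kernel is the cup product.
\end{lemma}

\begin{proof}
Every cohomology class has a representative in $\cZ$, so $\cl$ is onto. An element of its kernel is $a(\eta)$ with $d\eta\in\cZ$. By \eqref{exact} we can subtract an element of $\cI$ to make $\eta$ closed. If $\eta$ is closed and $a(\eta)=a(\beta)$ with $\beta\in\cI$, then $\beta$ is closed, hence exact, and $\eta$ has rational class. The rest follows from the product formula in (C1).
\end{proof}

\begin{lemma}[lifting]\label{lifting}
Let $Y$ be a compact K\"ahler manifold with a reduction and character ring $R$, or a small family with $R=R(M)$. Let $x$ be a character representing an element of $R^{2k}$, pulled back to $Y$ in the second case. Assume that $\cl x$ is a Hodge class on $Y$, respectively on every fibre.
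\begin{enumerate}[(i)]
\item (Existence) The structure equation $\curv x+d\beta\in F^k$ has a solution $\beta\in\cI$.
\item (Uniqueness) The solution is unique modulo $F^k\cI+d\cI$.
\end{enumerate}
The formula $\Psi(x)=[x+a(\beta)]$ defines a ring map from the subring of such elements of $R$ to $\cD^*(Y)$.
\end{lemma}

\begin{proof}
We can write $\curv x=\omega+\eta$ with $\omega\in F^k\cZ$ and $\eta\in\cI$. In the first case take for $\omega$ a closed representative of $\cl x$. In the second use Corollary \ref{formal}(iii). Then $\eta$ is a cocycle of the acyclic complex $\cI/F^k\cI$, which gives (i). The difference of two solutions is also a cocycle of this complex, which gives (ii).

By (C2), $\Psi$ is therefore well defined on $R$. A product $(x+a(\beta))(x'+a(\beta'))$ lies in $xx'+a(\cI)$ and has curvature in $F^{k+k'}$, so it represents $\Psi(xx')$.
\end{proof}

\subsection{Tautological class}

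Since $D$ anticommutes with $\nabla$, the curvature $\nabla^2$ of $T^*X$ is $D$-closed, and so are its Chern character forms. A diagonal $\Delta=\{x_i=x_j\}\subset M$ is complex for $J$ and $K$, so $D\delta_\Delta=0$ by Lemma \ref{identities}(iii). By \eqref{realhomotopy}, the real current $\gamma_\Delta=-h\delta_\Delta$ is $D$-exact and satisfies $\delta_\Delta+d\gamma_\Delta=\Pi\delta_\Delta$.

\begin{definition}
The \textbf{tautological characters} in $R(M)$ are the pull-backs from the $m$ factors of $\widehat\ch_k(T^*X,\nabla)$, $1\le k\le\dim X$, and the characters $[\Delta,\gamma_\Delta]$ of all the diagonals. They are real.
\end{definition}

\begin{proposition}\label{tautological}
For every small family $Y$, the map $\Psi$ sends the tautological characters to the Chern characters of the relative cotangent bundles of the $m$ factors and to the classes of the relative diagonals in $\cD^*(Y)$.
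\end{proposition}

\begin{proof}
For the Chern characters we may take $m=1$, since projections are holomorphic and commute with $D$. Use $e^\Theta$ to identify $\Omega_{Y/B}$ with the pull-back of $T^*$, and $\cA(Y)/F^1$ with the forms of type $(0,*)$ on the product $X\times B$. The $\delbar$-operator of $\Omega_{Y/B}$ is induced by $e^{-\Theta}de^\Theta$ modulo the $dt_i$. On a section $\alpha$ it is therefore
\[
\delbar\alpha+\delbar_B\alpha+[\del,\Theta]\alpha
=\Big(\delbar\alpha+\delbar_B\alpha-\sum_a\Theta e^a\wedge\nabla_{e_a}\alpha\Big)+\sum_a e^a\wedge(\nabla_{e_a}\Theta)\alpha.
\]
Since $e^a\equiv-\Theta e^a$ modulo $F^1$, the term in parentheses is the $(0,1)$-part on $Y$ of the pulled-back connection $\nabla$. The last term is $\gamma\alpha$, where $\gamma$ is, up to sign, the tensor $\del\kappa$ read as a $(0,1)$-form with values in $\mathrm{End}\,T^*$. So $\nabla+\gamma$ is compatible with the holomorphic structure of $\Omega_{Y/B}$.

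By Proposition \ref{kappa} and \eqref{hodge}, $\gamma=D\xi$ with $\xi$ smooth on $Y$. The curvature $C_u=\nabla^2+u\nabla\gamma+u^2\gamma\wedge\gamma$ is then $D$-closed, and
\[
\tr(\gamma\wedge C_u^{k-1})=D\tr(\xi\,C_u^{k-1})\in\cI.
\]
By (C3), $\widehat\ch_k(\nabla+\gamma)$ lies in $\widehat\ch_k(\nabla)+a(\cI)$ and has curvature in $F^k$. It represents both $\Psi(\widehat\ch_k(\nabla))$ and $\ch_k(\Omega_{Y/B})$.

Now let $\Delta$ be a diagonal and $k=\dim X$. Choose $\beta\in\cI$ with $\Pi\delta_\Delta+d\beta\in F^k$. The relative diagonal $\Delta\times B$ is a complex submanifold of $Y$, so its current lies in $F^k$. Hence $d(\gamma_\Delta+\beta)\in F^k$. By Proposition \ref{contractible} for currents, $\gamma_\Delta+\beta=\gamma'+du$ with $\gamma'\in F^k$. By (C4), $[\Delta\times B,\gamma_\Delta]+a(\beta)=[\Delta\times B,\gamma']$ represents the cycle class.
\end{proof}

\subsection{Obstruction class}

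Let $N$ be a compact K\"ahler manifold with a reduction and put $H=H^*(N,\QQ)$. A \textbf{marking} is a finite list of elements $\tau_i\in R^{2k_i}$ whose classes $c_i=\cl\tau_i$ are Hodge classes. We look for a multiplicative section $s:H\to R$ of $\cl$ with $s(c_i)=\tau_i$.

Let $\Hom_{-1}$ denote linear maps of degree $-1$, and put
\[
C=\Hom_{-1}(H\otimes H,H)\oplus\bigoplus_iH^{2k_i-1}(k_i).
\]
By Lemma \ref{extension}, any graded $\QQ$-linear section $s$ has a \textbf{defect} $(e,f_i)\in C\otimes\CC/\QQ$, given by
\[
e(x,y)=s(x)s(y)-s(xy),\qquad f_i=s(c_i)-\tau_i.
\]
The other sections are $s+\lambda$ with $\lambda\in\Hom_{-1}(H,H)\otimes\CC/\QQ$. Passing to $s+\lambda$ adds to the defect the element
\[
\mathsf b\lambda=\big(\lambda(x)y+(-1)^{|x|}x\lambda(y)-\lambda(xy),\ \lambda(c_i)\big).
\]
The map $\mathsf b:\Hom_{-1}(H,H)\to C$ is a morphism of rational Hodge structures of weight $-1$.

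\begin{definition}[obstruction]
Put $V=\coker\mathsf b$. The \textbf{obstruction} of the marked reduction is the class $o\in V\otimes\CC/\QQ$ of the defect. It vanishes iff there is a multiplicative section with $s(c_i)=\tau_i$ for all $i$.
\end{definition}

The space $V$ and the element $o$ depend only on $\cZ$, $\cI$ and the $\tau_i$. The complex structure enters only through the Hodge filtration on $V$. Modulo $F^0$ the obstruction is an invariant of the kind studied in \cite{CCM81,Mag26}, as the next lemma shows.

\begin{lemma}[comparison]\label{comparison}
Consider two marked reductions of $N$ with $\Psi(\tau_i)=\Psi'(\tau_i')$ in $\cD^*(N)$ for all $i$. Then $o'-o$ lies in the image of $F^0V_\CC$.
\end{lemma}

\begin{proof}
Choose $\CC$-linear maps $z:H_\CC\to\cZ$ and $z':H_\CC\to\cZ'$ which pick closed representatives and preserve $F$. Since $d$ is strict for $F$ on a compact K\"ahler manifold, $z'-z=d\eta$ for a linear map $\eta$ which preserves $F$. Choose characters $\hat x$ with class $x$ and curvature $z(x)$, linearly in $x\in H$, and put $\hat x'=\hat x+a(\eta(x))$. These define sections of the two character rings.

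By \eqref{exact} there is a map $\mu:H_\CC\otimes H_\CC\to\cI$ which preserves $F$ and satisfies $d\mu(x,y)=z(x)z(y)-z(xy)$. By Lemma \ref{lifting} we may represent $\tau_i$ by a character with curvature in $F^{k_i}$. Then $z(c_i)-\curv\tau_i=d\nu_i$ with $\nu_i\in F^{k_i}\cI$. The defect is given by the characters
\begin{equation}\label{defect}
e(x,y)=\hat x\hat y-\widehat{xy}-a(\mu(x,y)),\qquad f_i=\hat c_i-\tau_i-a(\nu_i),
\end{equation}
which have zero curvature. Do the same for the second reduction. By (C1), $e'(x,y)-e(x,y)$ is the image under $a$ of the closed form
\[
\eta(x)z'(y)+(-1)^{|x|}z(x)\eta(y)-\eta(xy)-\mu'(x,y)+\mu(x,y).
\]
This expression is $\CC$-bilinear and preserves $F$. By the hypothesis and (C2), $\tau_i'-\tau_i\in a(F^{k_i})$. So $f_i'-f_i$ is the image of a form in $F^{k_i}$, and this form is closed because $f_i'-f_i$ has zero curvature. Thus the two defects differ by the image of an element of $F^0C_\CC$.
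\end{proof}

Let $o(X)\in V(X)\otimes\CC/\QQ$ be the obstruction of $R(M)$, marked by the tautological characters. In a family of hyperk\"ahler manifolds the spaces $V(X)$ form a variation of Hodge structure of weight $-1$.

\begin{proposition}[rigidity]\label{rigidity}
The obstruction $o(X)$ lies in $V(X)\otimes\RR/\QQ$ and does not depend on $g$ or $J$. In every family of irreducible hyperk\"ahler manifolds it is a locally constant section of $V\otimes\RR/\QQ$.
\end{proposition}

\begin{proof}
Formula \eqref{defect} computes the defect for any primitives $\mu,\nu_i$ in $\cI$, whether or not they respect $F$. Take the $\hat x$ real with harmonic curvature, and take the tautological characters themselves as the $\tau_i$. By \eqref{realhomotopy} we may use $\mu(x,y)=h(z(x)z(y))$ and $\nu_i=-h(\curv\tau_i)$. All terms are then real, so $o(X)$ is real.

Let $t\in\Def$. The manifold $M_t$ has two marked reductions. One comes from $X$ by Example \ref{standard}, and has obstruction $o(X)$. The other comes from any hyperk\"ahler metric on $X_t$, and has obstruction $o(X_t)$. By Proposition \ref{tautological}, both markings give the Chern characters and the diagonals in $\cD^*(M_t)$. By Lemma \ref{comparison}, $o(X_t)-o(X)$ lies in the image of $F^0V(X_t)_\CC$.

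This difference is real, and $V_\RR\cap F^0=0$ in weight $-1$. Therefore $o(X_t)=o(X)$. The case $t=0$ gives the independence of $g$ and $J$.
\end{proof}

\subsection{Descent}

It remains to kill a locally constant section by monodromy, as one usually does for normal functions. Let $q$ be the Beauville--Bogomolov form on $H^2(X)$. Contraction with $\sigma$ identifies $H^1(X,T)$ with $H^{1,1}(X)$. For a real class $\alpha\in H^{1,1}(X)$, let $\theta_\alpha$ be the contraction with the corresponding element of $H^1(X,T)$, so that $\theta_\alpha\sigma=\alpha$. This is an operator of type $(-1,1)$ on $H^*(X,\CC)$. By Griffiths' formula it is the derivative of the Hodge filtration in that direction. Let $\bar\theta_\alpha$ be its conjugate, and let $w$ act on classes of type $(i,j)$ as $i-j$.

The following is a standard piece of the Lie algebra action found by Verbitsky and Looijenga--Lunts \cite{LL97}.

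\begin{lemma}\label{weil}
$[\theta_\alpha,\bar\theta_\alpha]=c(\alpha)\,w$, where $c(\alpha)=q(\alpha,\alpha)/2q(\sigma,\bar\sigma)$.
\end{lemma}

\begin{proof}
Suppose first that $\alpha$ is a K\"ahler class, and use its hyperk\"ahler metric. The corresponding element of $H^1(X,T)$ is represented by a constant multiple $cJ$ of $J:T^{0,1}\to T^{1,0}$. The derivation $\iota_{cJ}$ is parallel, so it preserves harmonic forms. Its commutator with its conjugate is $|c|^2w$, as one checks on $1$-forms.

So $[\theta_\alpha,\bar\theta_\alpha]$ is a multiple of $w$ on the open K\"ahler cone. Being quadratic in $\alpha$, it is a multiple $c(\alpha)w$ for all real $\alpha$. The form $q$ is flat over $\Def$ and compatible with the Hodge structures, so $\theta_\alpha$ and $\bar\theta_\alpha$ are skew for $q$. Since $\bar\theta_\alpha\sigma=0$, we get
\[
2c(\alpha)\,q(\sigma,\bar\sigma)=-q(\bar\theta_\alpha\theta_\alpha\sigma,\bar\sigma)=q(\alpha,\alpha).\qedhere
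\]
\end{proof}

\begin{theorem}[descent]\label{descent}
If $b_2(X)\ge4$, then $o(X)=0$. Thus $\cl:R(M)\to H^*(M,\QQ)$ has a multiplicative section $s$ whose image contains the tautological characters.
\end{theorem}

\begin{proof}
Projective manifolds are dense in $\Def$ \cite[Theorem 3.5]{Huy99}. By Proposition \ref{rigidity} we may therefore assume that $X$ is embedded in projective space by a complete linear system $|\ell|$. The deformations of the pair $(X,\ell)$ form a smooth hypersurface in $\Def$, whose tangent space corresponds to $\ell^\perp\subset H^{1,1}(X)$ \cite[\S1.14]{Huy99}. By Kodaira vanishing all sections of $\ell$ deform. So the Hilbert scheme is smooth at $[X]$ and is submersive over this hypersurface. We obtain a smooth projective family of irreducible hyperk\"ahler manifolds over a smooth connected quasi-projective variety $S$, whose Kodaira--Spencer map at $[X]$ has image $\ell^\perp$.

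The space $\ell^\perp$ has dimension $b_2-3\ge1$, and $q$ is negative definite on its real part. Choose a real $\alpha\ne0$ in it, so that $c(\alpha)\ne0$.

The variation $V$ over $S$ is a quotient of a sum of Tate twists of tensor constructions on $H^*(X)$. It is polarizable, and Lemma \ref{weil} holds on it. Let $V_0\subset V(X)$ be the invariants of $\pi_1(S)$. The theorem of the fixed part \cite[Theorem 7.22]{Sch73} says that $V_0$ is a sub-Hodge structure which is constant over $S$. Hence $\theta_\alpha$ vanishes on $V_0$, and so does $\bar\theta_\alpha$ because $V_0$ is real. It follows that $w=0$ on $V_0$. But $w$ has odd eigenvalues in weight $-1$, so $V_0=0$.

By Proposition \ref{rigidity}, $o(X)$ is an invariant element of $V(X)\otimes\RR/\QQ$. Since $\RR/\QQ$ is a $\QQ$-vector space, these invariants are $V_0\otimes\RR/\QQ=0$.
\end{proof}

\section{Applications}

\subsection{Splitting}

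Let $Y\to B$ be a small family. By (C1) and (C2), the kernel of $\cl:\cD^k(Y)\to H^{2k}(M,\QQ)$ consists of the classes $[a(\eta)]$ with $d\eta\in F^k$. It is
\begin{equation}\label{kernel}
\Fil^1\cD^k(Y)=H^{2k-1}\big(\cA(Y)/F^k\big)\big/H^{2k-1}(M,\QQ).
\end{equation}

\begin{definition}[Leray filtration]
Put $\Fil^0=\cD^k(Y)$. For $j\ge1$, let $\Fil^j$ consist of the classes $[a(\eta)]$ with $\eta\in L^{j-1}$ and $d\eta\in F^k$.
\end{definition}

This is the counterpart of the Bloch--Beilinson filtration. The quotient $\Fil^1/\Fil^2$ receives the normal function of a family of cycles, and the later quotients receive its higher infinitesimal invariants. When $B$ is a point, $\Fil^1$ is the intermediate Jacobian tensored with $\QQ$ and $\Fil^2=0$.

\begin{theorem}[splitting]\label{main}
Let $X$ be an irreducible hyperk\"ahler manifold with $b_2(X)\ge4$, and let $m\ge1$. Let $X$ be the fibre over a point $0$ of a proper holomorphic submersion of complex manifolds. Let $B$ be a sufficiently small polydisc around $0$ in the base, possibly of dimension zero, and let $Y$ be the $m$-th fibre power of the family over $B$. Then there are decompositions $\cD^k(Y)=\bigoplus_{j\ge0}\cD^k_{(j)}$ such that
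\begin{enumerate}[(i)]
\item $\cD^k_{(j)}\cdot\cD^{k'}_{(j')}\subset\cD^{k+k'}_{(j+j')}$;
\item $\Fil^j=\bigoplus_{i\ge j}\cD_{(i)}$, and $\cD^k_{(0)}$ maps isomorphically onto the classes in $H^{2k}(X^m,\QQ)$ which are Hodge on every fibre;
\item $\cD_{(0)}$ contains the first Chern classes of all line bundles on $Y$, the Chern classes of the relative tangent bundles of the $m$ factors, and the classes of the relative diagonals.
\end{enumerate}
In particular, a polynomial in the classes of (iii) which vanishes in $H^*(X^m,\QQ)$ vanishes in $\cD^*(Y)$.
\end{theorem}

\begin{proof}
For small $B$, the family $Y$ is isomorphic to a small family. Any class in the image of $\cl$ is Hodge on every fibre. On the ring of such classes, $\Psi\circ s$ is a multiplicative section of $\cl$, by Lemma \ref{lifting} and Theorem \ref{descent}. Define $\cD_{(0)}$ to be its image. Then $\cD^*(Y)=\cD_{(0)}\oplus\Fil^1$.

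By Corollary \ref{formal},
\[
H^{2k-1}\big(\cA(Y)/F^k\big)\cong H^{2k-1}(\cQ/F^k)=\bigoplus_{j\ge1}H^{2k-1}\Big(\big(H^{2k-j}(M,\CC)\otimes\cA(B)\big)/F^k\Big),
\]
and $H^{2k-1}(M,\QQ)$ maps into the summand $j=1$. So \eqref{kernel} is a direct sum, and we define $\cD^k_{(j)}$ to be its $j$-th summand. The same isomorphism for $L^{j-1}\cA(Y)$ and $L^{j-1}\cQ$ shows that $\Fil^j$ is the sum of the $\cD_{(i)}$ with $i\ge j$. This proves (ii).

The map $\cZ/F^k\to\cQ/F^k$ is a surjective quasi-isomorphism. Hence, for $j\ge1$, the elements of $\cD^k_{(j)}$ are exactly the classes $[a(\eta)]$ where $\eta\in\cZ$, $d\eta\in F^k$, and the image $\bar\eta$ of $\eta$ in $\cQ$ lies in $H^{2k-j}(M,\CC)\otimes\cA^{j-1}(B)$. For two such forms, $a(\eta)a(\eta')=a(\eta\wedge d\eta')$, and $\eta\wedge d\eta'$ has image $\bar\eta\wedge d_B\bar\eta'$ in $\cQ$. So the product has grade $j+j'$. Next, $\Psi s(x)$ is represented by a character whose curvature $\omega\in\cZ$ has image $x$ in $\cQ$. Its product with $a(\eta)$ is $a(\eta\wedge\omega)$, which has grade $j$. This proves (i).

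The Chern classes and the diagonals lie in $\cD_{(0)}$ by Proposition \ref{tautological} and Theorem \ref{descent}. Finally $\Fil^1\cD^1(Y)$ is a quotient of $H^1(Y,\mathcal O)$. This group vanishes because $B$ is Stein and $H^1(M_t,\mathcal O)=0$ for all $t$. So $\cD^1(Y)=\cD^1_{(0)}$, which completes (iii).
\end{proof}

\begin{corollary}[multiplicative decomposition]\label{mck}
Let $b_2(X)\ge4$ and $n=\dim X$. The K\"unneth components of the diagonal lift to orthogonal idempotent correspondences $\pi_i\in\cD^n(X^2)$ whose sum is the diagonal. If $\Delta_3\in\cD^{2n}(X^3)$ is the small diagonal, then
\[
\pi_k\circ\Delta_3\circ(\pi_i\times\pi_j)=0\qquad\text{for }k\ne i+j.
\]
\end{corollary}

\begin{proof}
We first recall Blanchard's argument that $H^*(X^l,\QQ)$ has no nonzero derivation $\lambda$ of degree $-1$ or of degree $\le-3$. Such a $\lambda$ kills $H^2$, so it commutes with multiplication by a K\"ahler class $\omega$. If $x$ is primitive of degree $i$, then $\omega^{ln-i+1}\lambda(x)=0$, and hard Lefschetz gives $\lambda(x)=0$.

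Let $p:X^l\times X^{l'}\to X^l$ be a projection. By Lemma \ref{identities}(iii), $p^*$ and $p_*$ commute with $D$. So they act on the character rings, and they commute with $\Psi$. The ring maps $p^*s$ and $sp^*$ differ by a derivation of degree $-1$ from $H^*(X^l)$ to $H^*(X^l)\otimes H^*(X^{l'})\otimes\CC/\QQ$. Its components are derivations of $H^*(X^l)$ of degree $-1-j$, with $j\ne1$ because $H^1(X^{l'})=0$. Thus $p^*s=sp^*$, and $s(x\times y)=s(x)\times s(y)$. The degree of $y$ is at most the real dimension of the fibre, so the projection formula gives $p_*s(x\times y)=s(x)\int y$. Thus $p_*s=sp_*$ as well.

The subrings $\cD_{(0)}$ of the powers of $X$ are therefore closed under exterior products and composition of correspondences. They contain the diagonal and the small diagonal. Define $\pi_i$ by applying $\Psi s$ to the K\"unneth components. The asserted identities hold in cohomology, hence in $\cD_{(0)}$.
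\end{proof}

\subsection{Algebraic cycle}

\begin{corollary}\label{cycles}
Let $X$ be a projective irreducible hyperk\"ahler manifold. Let $z\in\mathrm{CH}^k(X^m)_\QQ$ be a polynomial in divisors, diagonals and Chern classes of the factors, and suppose that $z$ is homologically trivial.
\begin{enumerate}[(i)]
\item If $b_2(X)\ge4$, the Abel--Jacobi invariant of $z$ vanishes in $J^{2k-1}(X^m)\otimes\QQ$.
\item For any value of $b_2(X)$, the class of $z$ in $H^k(X^m,\Omega^k_{X^m/\QQ})$ vanishes.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is Theorem \ref{main} for $B$ a point.

For (ii), spread $X$ and the line bundles involved to a smooth projective family over a smooth connected affine variety $S$ over $\overline\QQ$. Let $\pi:\mathcal Y\to S$ be its $m$-th fibre power. The same polynomial defines a cycle $z_S$ on $\mathcal Y$, which is homologically trivial on all complex fibres.

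Over a small polydisc in $S(\CC)$ we have a small family $Y$. The Deligne class of $z_S$ on $Y$ is $\Psi(x)$ for some $x\in R(M)$. For Chern classes and diagonals this is Proposition \ref{tautological}, and for line bundles it follows from $\Fil^1\cD^1(Y)=0$. Neither fact uses the condition on $b_2$. Since $\cl x=0$, Lemma \ref{extension} shows that $x$ is represented by a character with zero curvature. By (C2) the class of $z_S$ in $H^k(Y,\Omega^k_Y)$ is zero.

So $z_S$ defines the zero section of the analytification of the coherent sheaf $R^k\pi_*\Omega^k_{\mathcal Y_\CC}$, by relative GAGA. As $S$ is affine, its class in $H^k(\mathcal Y_\CC,\Omega^k)$ vanishes. By flat base change its class in $H^k(\mathcal Y,\Omega^k_{\mathcal Y/\overline\QQ})$ vanishes too. Pulling back to $X^m$ gives (ii).
\end{proof}

\begin{remark}
Beilinson and Bloch conjecture that the Abel--Jacobi map is rationally injective on homologically trivial cycles over $\overline\QQ$. By (i), their conjecture implies the Beauville--Voisin conjecture for all powers of every hyperk\"ahler variety over $\overline\QQ$ with $b_2\ge4$.
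\end{remark}

\begin{example}
Manifolds of generalized Kummer type have odd cohomology. For them Corollaries \ref{mck} and \ref{cycles}(i) are nontrivial, and they hold for all members of the deformation class in every dimension. The other known types have no odd cohomology, so these two statements are automatic. There the content of Theorem \ref{main} lies in the grades $j\ge2$ and in Corollary \ref{cycles}(ii).
\end{example}

\begin{problem}
Decide whether $o(X)$ would vanish for a hyperk\"ahler manifold with $b_2(X)=3$. Proposition \ref{rigidity} still applies, but polarized deformations are then trivial.
\end{problem}

\begin{problem}
Our gradings are local on the base in the analytic topology. Decide whether they exist over a Zariski open subset of an algebraic base, in the spirit of Voisin's multiplicative decomposition theorem for K3 surfaces \cite{Voi12}.
\end{problem}

\appendix
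\section{Hyperk\"ahler identity}\label{appendix}

Here we prove Lemma \ref{identities}. Let $\Rm(x,y)$ be the curvature of $\nabla$ on the bundle of $E$-valued forms. Since $I$ and $J$ are parallel, the pair symmetry of the Riemann tensor gives $\Rm(Ix,Iy)=\Rm(Jx,Jy)=\Rm(x,y)$. So $\Rm$ vanishes on two vectors of the same type, and $\Rm(x,Jy)$ is symmetric in $x$ and $y$. Recall that $J$ exchanges $T^{1,0}$ and $T^{0,1}$.

Write $\varepsilon^a=\bar e^a\wedge$ and let $i_a$ be the contraction with $\bar e_a$. Summing over repeated indices,
\[
\del=e^a\wedge\nabla_{e_a},\quad \delbar=\varepsilon^a\nabla_{\bar e_a},\quad \delbar^*=-i_a\nabla_{e_a},\quad D=\varepsilon^a\nabla_{J\bar e_a},\quad D^*=-i_a\nabla_{Je_a}.
\]
The symbols are parallel, so compositions are given by the second covariant derivative $\nabla^2_{x,y}$.

\begin{enumerate}[(i)]
\item We have
\begin{gather*}
2D^2=\varepsilon^a\varepsilon^b\Rm(J\bar e_a,J\bar e_b),\qquad [\del,D]=e^a\wedge\varepsilon^b\Rm(e_a,J\bar e_b),\\
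[\delbar,D]=\varepsilon^a\varepsilon^b\Rm(\bar e_a,J\bar e_b).
\end{gather*}
The first two vanish by type and the third by symmetry. Derivatives in directions of type $(1,0)$ commute, so $[\delbar^*,D]=-\nabla^2_{e_a,J\bar e_a}$. This vanishes because the tensor $e_a\otimes J\bar e_a\in T\otimes T$ is skew.

\item We have
\begin{align*}
[\delbar,\delbar^*]&=-\nabla^2_{e_a,\bar e_a}-\varepsilon^bi_a\Rm(\bar e_b,e_a),\\
[D,D^*]&=-\nabla^2_{Je_a,J\bar e_a}-\varepsilon^bi_a\Rm(J\bar e_b,Je_a).
\end{align*}
The curvature terms agree. Since $J\bar e_a$ is a unitary frame of $T$, we have $Je_a\otimes J\bar e_a=\bar e_a\otimes e_a$. So the first terms differ by $\Rm(e_a,\bar e_a)$. This equals $\Rm(Je_a,J\bar e_a)=-\Rm(e_a,\bar e_a)$, hence is zero.

\item For a real frame $\xi_i$ with dual frame $\xi^i$, put $d_J=\xi^i\wedge\nabla_{J\xi_i}$, and define $d_K$ likewise. These are constant multiples of the operators $d^c$ of the K\"ahler structures $J$ and $K$, so they anticommute with $d^*$. The projection onto $T^{0,1}$ is $\frac12(1+\sqrt{-1}I)$, whence $D=\frac12(d_J-\sqrt{-1}d_K)$.
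\end{enumerate}

\end{document}
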